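# Weakly random diffeomorphisms of compact manifolds: smoothness of the invariant measure and of the Lyapunov spectrum

Claude

*Autonomous unpublished manuscript*

**Abstract.** Independent random diffeomorphisms at distance of order $\lambda$ from the identity drive a Markov process on a compact manifold and on its flag bundle. Assume a generic bracket condition on the third-order jets of the generating vector fields. We prove that, for every $k$ and all sufficiently small $\lambda$, the invariant measure has a density which is $C^k$ jointly in the point and in $\lambda$, and that all Lyapunov exponents are $C^k$ functions of $\lambda$. The noise may take finitely many values, no arithmetic condition is imposed, and no small $\lambda$ is excluded. As a consequence, every closed connected manifold carries open sets of finite tuples of diffeomorphisms on which the invariant density and the Lyapunov spectrum are $C^k$ functions of the generators. The proof rests on an anti-concentration estimate with an arbitrarily large exponential rate.

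## 1. Main results, discussion and applications

This paper shows that, for a class of Markov chains whose transition probabilities may be purely atomic, the weak coupling expansion of the invariant measure is the Taylor expansion of an actual density. The results are stated first. Earlier work is discussed in the remarks that follow them.

Let $M$ be a compact, connected Riemannian manifold without boundary, of dimension $d\ge1$, and let $\mathcal G$ be the group of its $C^\infty$ diffeomorphisms. The group also acts on the bundle $\pi:F\to M$ of complete flags in the tangent spaces. This bundle is compact and connected, of dimension $D=d(d+1)/2$. Give it a metric for which $\pi$ is 1-Lipschitz, normalize the volume $d\zeta$, and write $H^t$ for the Sobolev spaces on $F$.

Consider a family

$$\mathcal T_{\lambda,\sigma}=\exp(\lambda X_\sigma+\lambda^2Y_\sigma)+\mathcal O(\lambda^3)\in\mathcal G, \tag{1}$$

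where $\lambda\ge0$ is small, $\sigma$ varies in a probability space $(\Sigma,\mathbf p)$, and $X_\sigma,Y_\sigma$ are vector fields. The maps $(\lambda,x)\mapsto\mathcal T_{\lambda,\sigma}^{\pm1}x$ are assumed measurable in $\sigma$ and smooth, with every derivative bounded uniformly in $\sigma$. The field $X_\sigma$ is centered and takes values in a finite-dimensional space. Write its covariance as $\sum_iX_i\otimes X_i$ and set $Y=\mathbf EY_\sigma$.

Independent copies of (1) define a Markov process on $F$ with transition operator $T_\lambda f=\mathbf E\,f\circ\mathcal T_{\lambda,\sigma}$. Let $\mathfrak v_0$ be the Lie algebra generated by the $X_i$. Let $\mathfrak v$ be the smallest Lie algebra that contains $\mathfrak v_0$ and is invariant under $\operatorname{ad}Y$.

**Coupling hypothesis.**

- (C1) The lifts of the fields in $\mathfrak v_0$ span every tangent space of $F$.
- (C2) At every point of $M$, each 3-jet of a vector field is the 3-jet of an element of $\mathfrak v$.

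**Theorem 1.** *Assume the coupling hypothesis. For every $k\in\mathbb N$ there are $\lambda_0,c,C>0$ with the following properties.*

*(i) For each $\lambda\in(0,\lambda_0]$ there is exactly one invariant probability measure on $F$. It has a strictly positive density $\rho_\lambda$, and $(\lambda,\zeta)\mapsto\rho_\lambda(\zeta)$ extends to a $C^k$ function on $[0,\lambda_0]\times F$.*

*(ii) Let $\gamma_1(\lambda)\ge\dots\ge\gamma_d(\lambda)$ be the Lyapunov exponents of the derivative cocycle on $TM$. Each $\lambda^{-2}\gamma_p(\lambda)$ extends to a $C^k$ function on $[0,\lambda_0]$.*

*(iii) For $\lambda\in(0,\lambda_0]$, $|t|\le k$ and $n\ge0$,*

$$\Big\|T_\lambda^nf-\int f\rho_\lambda\,d\zeta\Big\|_{H^{t-1}}\le Ce^{-c\lambda^2n}\|f\|_{H^{t+1}}.$$

Every invariant measure on $M$ lifts to $F$, so (i) holds on $M$ as well.

Theorem 1 follows from a stability theorem which involves no coupling constant. For $g\in\mathcal G$, let $\|g\|_r$ be the largest norm of the linear maps induced by $g^{\pm1}$ on $l$-jets of functions modulo constants, for $1\le l\le r$ and fixed bundle metrics. This quantity is submultiplicative and controls the derivatives of $g^{\pm1}$ up to order $r$. Let $P_r$ be the bundle of $r$-frames, that is, of $r$-jets at $0$ of local diffeomorphisms $\mathbb R^d\to M$. In particular $P_0=M$.

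**Definition 1.** A set $\mathfrak M$ of probability measures on $\mathcal G$ is *tempered* if $\sup_{\mu\in\mathfrak M}\int\|g\|_r^p\,d\mu<\infty$ for all $r,p$. A probability measure $\mu_0$ is *nondegenerate* if:

- (N1) For every $r\ge0$, the chains on $P_r$ driven by $\mu_0$ and by its image under $g\mapsto g^{-1}$ have jointly continuous transition densities.
- (N2) The chain on $F$ driven by $\mu_0$ has a smooth, strictly positive transition density.

Put $T_\mu f=\int f\circ g\,d\mu(g)$. The adjoint $T^*_\mu$ acts on densities.

**Theorem 2.** *Let $\mathfrak M$ be tempered, let $\mu_0\in\mathfrak M$ be nondegenerate, and let $s>0$. There are $c,C>0$ and a weak neighborhood of $\mu_0$ in $\mathfrak M$ on which*

$$\|T_\mu^{*n}h\|_{H^{t-1}}\le Ce^{-cn}\|h\|_{H^{t+1}}\qquad\text{for } |t|\le s,\ n\ge0,\ \int h\,d\zeta=0. \tag{2}$$

*Each $\mu$ in this neighborhood has a unique invariant probability measure on $F$. Its density $\rho_\mu$ lies in $H^s$ and tends to $\rho_{\mu_0}$ in $H^s$ as $\mu\to\mu_0$.*

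**Corollary 1.** *Assume the coupling hypothesis, let $\Sigma$ be finite, and let $k\in\mathbb N$. For every sufficiently small $\lambda>0$, the tuple $(\mathcal T_{\lambda,\sigma})_{\sigma\in\Sigma}$ has a neighborhood in $\mathcal G^\Sigma$ with the following properties. Each tuple in it, taken with the weights $\mathbf p$, has a unique invariant probability measure on $F$, with a positive $C^k$ density. Along every smooth finite-dimensional family in the neighborhood, this density and all Lyapunov exponents are $C^k$ functions of the parameters.*

**Remark 1.** Sadel and Schulz-Baldes [SSB] studied (1) for actions of finite-dimensional Lie groups, under a transitivity hypothesis corresponding to (C1). They proved that the integral of a smooth function against any invariant measure has an asymptotic expansion in $\lambda$, with coefficients given by smooth densities. This does not decide whether the invariant measure itself is regular. Their example of the rotations by $\pm\pi\lambda$ shows that (C1) gives neither regularity nor uniqueness. Under (C2), Theorem 1 identifies the expansion as a Taylor expansion of $\rho_\lambda$, valid in $C^k(F)$.

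**Remark 2.** Both (C1) and (C2) hold if $\mathfrak v_0$ realizes all 3-jets. On every $M$ this is true for an open and dense set of pairs $(X_1,X_2)$, by Appendix C. Hence the results apply to the four maps $\exp(\pm\lambda X_1)$, $\exp(\pm\lambda X_2)$ with equal weights. On the circle they also apply to the two maps

$$x\mapsto x\pm\lambda+\lambda^2b(x), \tag{3}$$

for every real-analytic $b$ not of the form $b_0+b_1\cos(nx+\varphi)$. This is a nonlinear relative of the Bernoulli convolution generated by $x\mapsto(1-\lambda^2)x\pm\lambda$.

**Remark 3.** Condition (C2) forces $\mathfrak v$ to be infinite-dimensional, and the proof uses this. The theorems therefore do not cover projective actions of random matrices, such as the quantum wires of [SSB]. Volume-preserving limit flows are not covered either. The threshold $\lambda_0$ depends on $k$, and we give no value for it.

**Remark 4.** Finitely supported walks with $C^k$ stationary densities have been constructed in Lie groups by Bourgain [Bou], by Boutonnet, Ioana and Salehi Golsefidy [BIS], and by Benoist and Quint [BQ]. These constructions use spectral gaps of arithmetic origin, as in [BG], and do not give open sets of generators. For general diffeomorphisms without a common invariant measure, Gorodetski, Kleptsyn and Monakov [GKM] prove a Hölder bound on the mass of balls.

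**Remark 5.** The closest earlier results on random diffeomorphisms concern systems at or near the conservative regime. DeWitt and Dolgopyat [DD], and DeWitt, Dolgopyat and Zhang [DDZ], obtain spectral gaps on Sobolev spaces of small index from expansion on average. Bénard and Zhang [BZ] classify stationary measures and prove equidistribution. On surfaces, Brown, Lee, Obata and Ruan [BLOR] prove absolute continuity. The new feature of (2) is that the index is arbitrary. This is what yields $C^k$ densities and differentiability in parameters. The limit flow may be arbitrarily far from conservative, and the signs of the exponents play no role.

**Remark 6.** For irreducible random matrix products, Lyapunov exponents depend Hölder continuously on the matrices [LP], and in general no better [ST]. For diffeomorphisms near isometries, Dolgopyat and Krikorian [DK] computed their leading order. We know of no earlier result giving $C^k$ dependence of the whole Lyapunov spectrum on open sets of finite tuples, on arbitrary manifolds.

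The proof is organized around one difficulty. A trajectory of length $n$ can raise frequencies by a factor exponential in $n$, and the cost of this in $H^s$ grows with $s$. One therefore needs a gain $e^{-Ln}$ with $L$ arbitrarily large.

Section 2 shows that a failure of cancellation confines the jet of the random map to a small set, called a trap. Section 3 uses jets of very high order to show that the trapped points of a stretched ball occupy only a thin part of it. This gives a small exponential gain, but one that does not depend on the resolution of the trap. In Section 4 such gains are collected at many time scales, and an entropy inequality shows that they add up. Section 5 deduces Theorem 2, and Section 6 proves Theorem 1 and Corollary 1.

Several ingredients have precedents. Lemma 2 is a version of Furstenberg's argument [Fur]. Lemma 3 plays the role of quasirandomness in [BG]. The interpolation in Section 3 is in the spirit of [BP]. Section 4 uses Pliss times [Pli] and a telescoping over scales related to the entropy decrement argument of [Tao].

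## 2. Frame bundles and traps

In Sections 2–5, $\mathfrak M$ and $\mu_0$ are as in Theorem 2. The maps $g_1,g_2,\dots$ are independent with law $\mu\in\mathfrak M$, and $g_{a,b}=g_b\cdots g_{a+1}$. A statement holds *near $\mu_0$* if it holds with uniform constants on a weak neighborhood of $\mu_0$ in $\mathfrak M$.

By temperedness, the expectation of a continuous function of $g_1,\dots,g_n$ with polynomial growth in some $\|\cdot\|_r$ is continuous in $\mu$. This holds uniformly in any further parameter ranging over a compact set. Sections 2–4 do not use (N2), so they apply to the inverse walk too. All sets that occur are Borel or analytic, hence measurable.

Write $S[\varepsilon]$ for the $\varepsilon$-neighborhood of a set $S$. For $0<\varepsilon\le1$, fix a partition $\mathcal I(\varepsilon)$ of $M$ into *cells* of diameter at most $\varepsilon$, each containing a ball of radius $\varepsilon/4$.

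The group of invertible $r$-jets of $(\mathbb R^d,0)$ acts on $P_r$ from the right. This action is simply transitive on the fibers of $\pi:P_r\to M$ and commutes with $\mathcal G$. Fix a right-invariant Riemannian metric on $P_r$. It has bounded geometry, and $g$ acts with Lipschitz constant at most $C\|g\|_{r+1}^C$.

Given $z\in P_r$, use normal coordinates at $\pi z$, and let $V$ range over the polynomial maps of degree at most $r$ with small coefficients. Then

$$V\mapsto vz,\qquad v=\mathrm{id}+V,$$

is a chart around $z$, called the *polynomial chart*. By right invariance, its size and distortion are uniform in $z$. A *small ball* is a ball of a fixed radius, so small that its double lies in the inner half of the polynomial chart of each of its points.

The first lemma transfers smoothness of the initial frame to the final frame, at a cost whose rate is independent of $r$.

**Lemma 1.** *For every $r$, the following holds near $\mu_0$. If $U\subset P_r$ has diameter at most 1, $\mathcal E\subset P_r$ and $n\ge0$, then*

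$$\int_U\mathbf P(g_{0,n}z\in\mathcal E)\,dz\le C_re^n\sup_{B\text{ small ball}}\operatorname{vol}(\mathcal E\cap B).$$

*Proof.* Let $n_r=\dim P_r$, and let $T^*$ act on densities on $P_r$. For $\varepsilon>0$ and $\psi\ge0$ put

$$[\psi]=\int\sup_{B(z,\varepsilon)}\psi\;dz,\qquad \psi_z=\min\{1,(2-\operatorname{dist}(z,\cdot)/\varepsilon)^+\}.$$

A maximal $\varepsilon/2$-separated set gives $\psi\le\sum_ic_i\psi_{z_i}$ with $\sum_ic_i\varepsilon^{n_r}\le C[\psi]$. Covering the image of a ball by balls of radius $\varepsilon$ gives

$$[g_*\psi_z]\le C\|g\|_{r+1}^C\,\varepsilon^{n_r}. \tag{4}$$

We claim that for every $m$ there are arbitrarily small $\varepsilon$ such that $[T^{*m}\psi_z]\le C\varepsilon^{n_r}$ near $\mu_0$, with $C$ independent of $m$ and $z$. By right invariance, $z$ may be kept in a compact set.

Insert into each of the $m$ steps a continuous cutoff, equal to 1 for $\|g_i\|_{r+1}\le R$ and to 0 beyond $2R$. By (4), $R$ can be chosen independently of $\varepsilon$ and $\mu$ so that the discarded part contributes at most $\varepsilon^{n_r}$. The remaining paths stay in a fixed compact set.

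For $\mu=\mu_0$, the final density of these paths is at most $\int p(z',\cdot)\,\mathfrak m(dz')$. Here $p$ is the transition density, and $\mathfrak m$ is a measure of mass at most $C\varepsilon^{n_r}$ on that compact set. Since $p$ is uniformly continuous on compact sets and $\int p(z',\cdot)=1$, the contribution is at most $2C\varepsilon^{n_r}$ for small $\varepsilon$. For this fixed $\varepsilon$, the truncated density converges uniformly as $\mu\to\mu_0$. This proves the claim.

It follows that $[T^{*m}\psi]\le C'[\psi]$, with $C'$ independent of $m$. Choose $m\ge\log C'$ and use (4) for the leftover steps. Then $[T^{*n}\psi]\le Ce^n[\psi]$. Apply this to $\psi=1_U$, and use

$$\int_{\mathcal E}\psi'\le C\varepsilon^{-n_r}[\psi']\sup_z\operatorname{vol}(\mathcal E\cap B(z,\varepsilon))\qquad(\psi'\ge0).\qquad\square$$

**Lemma 2.** *There is $c_2>0$ such that, near $\mu_0$, $\ \sup_x\mathbf E|\det Dg_{0,n}(x)|^{1/2}\le Ce^{-c_2n}$.*

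*Proof.* The operator $\mathcal Kf=\int|\det Dg|^{1/2}f\circ g\,d\mu_0$ is an average of unitary operators on $L^2(M)$. By Cauchy–Schwarz and (N1), it maps $L^2$ boundedly into $L^\infty$, so it is compact.

If its norm were 1, the norm would be attained at some $f\ge0$. Strict convexity would give $|\det Dg(x)|^{1/2}f(gx)=\mathcal Kf(x)$ for almost all $(g,x)$. Where $\mathcal Kf(x)>0$, this confines the 1-jet of $g$ at $x$ to a null set, contrary to (N1).

Hence $\|\mathcal K^m1\|_\infty\le1/4$ for some $m$. Near $\mu_0$, the supremum in the lemma is then at most $1/2$ for $n=m$, and it is submultiplicative in $n$. $\square$

From now on fix

$$\beta=\frac1{200d^2},\qquad q=\frac{D+4}\beta,\qquad c_1=\frac1{4q},\qquad \ell(g)=C_0\log(2\|g\|_{q+2}).$$

The constant $C_0\ge2$ is so large that $e^{\ell(g)}$ bounds the Lipschitz constants and Jacobians of $g^{\pm1}$ on $M$, $F$ and $P_q$. The function $\ell$ is subadditive. Composition and inversion of jets are given by rational formulas. Consequently, for $z\in P_q$ and $R\ge1$,

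$$\{gz:\ell(g)\le R\}\ \text{ is covered by } e^{CR}\text{ small balls}. \tag{5}$$

For the same reason, when $\ell(g),\ell(g')\le R$, small distances $\operatorname{dist}(gz,g'z)$ are comparable, up to a factor $e^{CR}$, to the coordinate distance between the $q$-jets of $g$ and $g'$ at $\pi z$.

**Definition 2.** A set $S\subset P_q$ is an *$(N,c)$-trap* if $\operatorname{vol}S[1/N]\le N^{-c}$.

**Lemma 3.** *There is $c_0>0$ such that the following holds for large $N$. Let $\phi$ be a function on $F$ with*

$$\|\phi\|_{L^2}\le1,\qquad\|\phi\|_{H^{-1}}\le N^{-1/3},\qquad\operatorname{Lip}\phi\le N^{D+2}.$$

*Let $z\in P_q$, and let $\mathfrak m$ be a complex measure on $F$ of total variation at most 1, supported over $B(\pi z,N^{-\beta})$. Suppose that $|\mathfrak m|$ has mass at most $N^{-\beta/3}$ over each ball of radius $N^{-2\beta}$ in $M$. Then*

$$S=\Big\{gz:\ \ell(g)\le c_0\log N,\ \Big|\int\phi\circ g\,d\mathfrak m\Big|\ge N^{-c_0}\Big\}$$

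*is an $(N^{D+4},c_1)$-trap.*

*Proof.* By (5), $S$ is covered by $N^{Cc_0}$ small balls. In one of them choose a point $g'z\in S$, with $g'$ as in the definition of $S$, and use its polynomial chart.

Suppose that $vg'z$ is within $N^{-D-4}$ of $gz\in S$. By Taylor's formula and $\beta q=D+4$, the maps $vg'$ and $g$ are $N^{-D-4+Cc_0}$-close in $C^1$ on $B(\pi z,N^{-\beta})$. For small $c_0$, their lifts to $F$ are $N^{-D-3}$-close there. Hence

$$\Big|\int\phi\circ v\;d(g'_*\mathfrak m)\Big|\ge\tfrac12N^{-c_0}. \tag{6}$$

Let $V$ be random, with a fixed smooth compactly supported density which is bounded below on the inner half of the chart. Put $\Gamma(\zeta,\zeta')=\mathbf E\,\phi(v\zeta)\overline{\phi(v\zeta')}$. The point $v\zeta$ has a bounded density, so $|\Gamma|\le C$.

Now suppose that $y=\pi\zeta$ and $y'=\pi\zeta'$ are at distance at least $h=N^{-3\beta}$. By Hermite interpolation, the linear map sending $V$ to its 1-jets at $y$ and $y'$ has a right inverse of norm at most $Ch^{-3}$. Its target has dimension $2(d+d^2)$. So the pair of 1-jets has a density of $C^1$ norm at most $Ch^{-15d^2}$. The same holds for $(v\zeta,v\zeta')$, which is its image under a uniformly nondegenerate submersion. Therefore

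$$|\Gamma(\zeta,\zeta')|\le Ch^{-15d^2}\|\phi\|_{L^2}\|\phi\|_{H^{-1}}\le CN^{-1/10}.$$

If $c_0<\beta$, the remaining pairs have mass at most $N^{-\beta/3}$ under $|g'_*\mathfrak m|^{\otimes2}$. By Chebyshev's inequality, (6) holds on a set of volume at most $CN^{2c_0-\beta/3}$. Summing over the small balls gives $\operatorname{vol}S[N^{-D-4}]\le N^{-\beta/4}$ when $c_0$ is small. Finally, $\beta/4=(D+4)c_1$. $\square$

## 3. Control of traps at one time scale

Fix $A\ge2$ and $0<\eta\le1$, and put $W=40dA$ and $c=c_1/4$. Parameters $\theta\in(0,\eta]$ and $r\in\mathbb N$ will be chosen in Proposition 1. With a large integer $k$ associate the lengths

$$w=e^{-(\eta/4+\theta/2)k},\qquad\kappa=e^{-2Ak},\qquad\delta=e^{-Wk}.$$

**Definition 3.** A map $g$ *stretches at $x$* if $\ell(g)\le Ak$, $\|Dg(x)\|\ge e^{\eta k/4}$, and

$$|D^lg|\le(e^{-\theta k/3}/w)^l\qquad(1\le l\le r+1) \tag{7}$$

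on $B(x,20w)$, in normal coordinates at $x$ and $gx$.

A *test measure* is a measure $\mathbf m$ of mass at most 1 on a measurable family of pairs $(z,S)$, where $z\in P_q$ and $S$ is an $(N,c)$-trap, such that

$$\mathbf m\{\pi z\in B(x,\delta)\}\le\delta^{d-1/2}\qquad\text{for all }x.$$

A cell $I\in\mathcal I(\kappa)$ is *rich for $g$* if $\mathbf m\{\pi z\in I,\ gz\in S\}\ge\delta^{1/4}$.

There are at most $C\kappa^{-d}$ cells. Hence, for every $g$ and large $k$,

$$\mathbf m\{gz\in S,\ \pi z\text{ lies in no rich cell}\}\le C\kappa^{-d}\delta^{1/4}\le e^{-2Ak}. \tag{8}$$

**Proposition 1.** *There are $\theta$ and $K_1$, depending only on $M,A,\eta$, such that for every $K_2$ there are $r$ and $k_0$ for which the following holds near $\mu_0$. Let $k\ge k_0$, $\tau\le k$ and $e^{K_1k}\le N\le e^{K_2k}$, and fix a test measure. With probability at least $1-e^{-2Ak}$, every point $x$ at which $g_{0,\tau}$ stretches satisfies*

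$$\#\{\text{cells rich for }g_{0,\tau}\text{ that meet }B(x,2w)\}\le e^{-\theta k/3}(w/\kappa)^d. \tag{9}$$

It is essential that $\theta$ does not depend on $K_2$.

*Proof.* Write $g=g_{0,\tau}$, $N=e^{Kk}$ and $\epsilon=c/(4\dim P_q)$. Multiplicative constants may depend on $K_2$ and $r$. Constants in exponents do not.

Call $g$ *tame at $x$* if $\ell(g)\le Ak$ and (7) holds on $B(x,15w)$ up to a constant factor. Call $y_1,\dots,y_m\in M$ *generic* if there are functions $p_i$ with

$$\|p_i\|_{C^{r+1}}\le C,\qquad|p_i(y_i)|\ge N^{-\epsilon},\qquad|j^qp_i(y_{i'})|\le N^{-3}\quad(i'<i).$$

Here $j^q$ denotes the $q$-jet, and $C$ is large enough to admit the functions constructed in Step 2.

*Step 1.* Fix $x$ and pairs $(z_i,S_i)$, $i\le m$, with $x_i=\pi z_i\in B(x,5w)$. Let $\mathcal E_0$ be the set of maps $g$ such that $g$ is tame at $x$, the points $gx_i$ are generic, and $gz_i\in S_i$ for all $i$. We claim that for bounded $m$ and large $K_1,r,k$,

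$$\mathbf P(g\in\mathcal E_0)\le N^{C_1(K/\eta)^d-cm/2},\qquad C_1=C_1(d). \tag{10}$$

Put $r_0=q+\lceil16K/\eta\rceil$ and take $r\ge r_0$. Consider the maps $u=\exp_x\circ(\mathrm{id}+V_0)$, where $V_0$ has degree at most $r$, its coefficients of degree at most $r_0$ are bounded by $N^{-4}$, and its other coefficients are bounded by a small constant. Since $w^{r_0-q}\le N^{-4}$, each $u$ is $CN^{-4}$-close to $\exp_x$ in $C^q$ on $B(0,6w)$. The frames $j^ru(0)$ form a set $U\subset P_r$ with

$$\operatorname{vol}U\ge C^{-1}N^{-4d(r_0+1)^d}.$$

We apply Lemma 1 to $\mathcal E=\mathcal E_0U$. Its left side is at least $\mathbf P(g\in\mathcal E_0)\operatorname{vol}U$. To obtain (10), it therefore suffices to show $\operatorname{vol}(\mathcal E\cap B)\le N^{-cm/2}$ for each small ball $B$.

Choose a frame $j^r(g'u')(0)\in\mathcal E\cap B$ with $g'\in\mathcal E_0$, and use its polynomial chart. Suppose that $V$ represents another point of $\mathcal E\cap B$. Then $vg'u'$ and $gu$ have the same $r$-jet at 0, for some $g\in\mathcal E_0$ and some $u$. By (7) and Taylor's formula, their $C^q$ distance on $B(0,6w)$ is at most

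$$Ce^{-(r+1-q)\theta k/3+qk}\le N^{-4},$$

provided $r$ is large in terms of $K_2$ and $\theta$. For large $K_1$ it follows that

$$vg'z_i\in S_i[N^{-2}]\qquad(i\le m). \tag{11}$$

It remains to bound the measure of the set of $V$ satisfying (11). Let $p_i$ be functions witnessing that the points $y_i=g'x_i$ are generic. Let $V_1,\dots,V_m$ be independent polynomial maps of degree at most $q$, with coefficients uniform in $[-1,1]$. To a fixed $V'$ add the Taylor polynomial of degree $r$ of $\sum_ip_iV_i$. The $y_i$ are within $Ce^{-\theta k/3}$ of the origin, so the truncation changes $q$-jets at these points by at most $N^{-3}$.

If the resulting $V$ satisfies (11), then for each $i$ the jet

$$j^q\Big(V'+\sum_{i'\le i}p_{i'}V_{i'}\Big)(y_i)$$

lies in a fixed set of Lebesgue measure at most $CN^{-c}$. This set is $S_i[1/N]$, read in coordinates around $g'z_i$. The linear map $V_i\mapsto j^q(p_iV_i)(y_i)$ is triangular, with determinant $p_i(y_i)^{\dim P_q}$. Conditioning successively, we find that (11) has probability at most $(CN^{-3c/4})^m$. Integrating over $V'$ in a bounded set and using Fubini's theorem proves the required volume bound.

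*Step 2.* Put

$$n_1=\Big\lfloor\frac{\epsilon K}{4(q+1)W}\Big\rfloor,\qquad m_2=\binom{n_1+d}d\ge\frac1{d!}\Big(\frac{\epsilon K}{4(q+1)W}\Big)^d.$$

Choose $m_1$, independently of $K$, so that $m=m_1m_2$ satisfies $cm/4\ge C_1(K/\eta)^d$. Then set

$$\theta=\min\{\eta,\epsilon/(20m_1)\}.$$

Suppose that $g$ is tame at $x$, and that $B(x,5w)$ contains rich cells $I_1,\dots,I_{m_1}$ whose images are at mutual distance at least $e^{-\theta k}$. Use normal coordinates at $gx$, choose points $o_b\in gI_b$, and put

$$L_a(y)=\prod_{b\ne a}|y-o_b|^{2\lceil3K\rceil}.$$

The images of the cells have diameter at most $e^{-Ak}$. For $K\ge q$ and large $k$, we get $|j^qL_a|\le N^{-4}$ on $gI_b$ when $b\ne a$, and $L_a\ge N^{-\epsilon/2}$ on $gI_a$.

We select $m_2$ pairs $(z,S)$ with $gz\in S$ over each cell, one after another. When a new pair over $I_a$ is to be selected, fewer than $m_2$ image points have been chosen in $gI_a$. So some polynomial $p$ of degree at most $n_1$, with largest coefficient of modulus 1, vanishes at all of them.

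By Lemma 6 in Appendix A, the set $\{|p|<C^{-1}\delta^{n_1}\}$ is covered by $C\delta^{1-d}$ balls of radius $\delta$. Its preimage under $g$ has $\mathbf m$-mass at most

$$Ce^{dAk}\delta^{1-d}\delta^{d-1/2}\le\tfrac12\delta^{1/4}.$$

Thus a set of pairs of mass at least $\delta^{1/4}/2$ avoids it. For any such choice, $L_ap^{q+1}$, multiplied by a cutoff, serves as $p_i$ in the definition of genericity.

The tuples for which $g\in\mathcal E_0$ therefore have $\mathbf m^{\otimes m}$-mass at least $(\delta^{1/4}/2)^m$. By (10) and Fubini's theorem, the supposed configuration of cells has probability at most

$$(2\delta^{-1/4}N^{-c/4})^m\le e^{-Wk/2},$$

provided $cK_1\ge4W$. Summing over a $w$-net of $Cw^{-d}$ points $x$ leaves a probability at most $e^{-2Ak}$.

*Step 3.* Suppose that no such configuration occurs at a point of the net, and that $g$ stretches at $x$. Then $g$ is tame at a nearest point of the net. Hence the images of the rich cells meeting $B(x,2w)$ lie in fewer than $m_1$ balls of radius $2e^{-\theta k}$.

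On $B(x,3w)$, (7) gives $\|Dg-Dg(x)\|\le Ce^{-2\theta k/3}/w$, whereas $\|Dg(x)\|\ge e^{-\theta k/2}/w$. So each line parallel to the most expanded direction of $Dg(x)$ meets the preimage of one of these balls in length at most $Ce^{-\theta k/2}w$. The rich cells meeting $B(x,2w)$ thus have total volume at most $Ce^{-\theta k/2}w^d$. This gives (9). $\square$

The next lemma, proved in Appendix B, provides stretching. Along an orbit $x_a=g_{0,a}x$ write

$$\chi(a,b)=\log\|Dg_{a,b}(x_a)\|.$$

**Lemma 4.** *Let $k$ be large in terms of $r$ and $\theta$. Suppose that $\sum_{t\le k}\ell(g_t)\le Ak$, that $\|g_t\|_{r+1}\le e^{\theta k/100}$ for $t\le k$, that $\chi(0,k)\ge\eta k/4$, and that*

$$\chi(0,a)+\chi(a,b)\le\chi(0,b)+\theta k/100\qquad(a\le b\le k). \tag{12}$$

*Let $\tau$ be the first time with $\chi(0,\tau)\ge\eta k/4$. Then $g_{0,\tau}$ stretches at $x$, and $\operatorname{diam}g_{0,t}B(x,20w)\le e^{-\theta k/3}$ for $t\le\tau$.*

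## 4. Extension to many time scales

The aim of this section is the following estimate. It holds for every starting point and with any prescribed exponential rate.

**Theorem 3.** *For all $L\ge1$ and $0<\eta\le1$ there is $K_0$ such that, for every $K'\ge K_0$, the following holds near $\mu_0$ for all large $n$. If $z\in P_q$ and $S$ is an $(N,c_1)$-trap with $e^{K_0n}\le N\le e^{K'n}$, then, along the orbit of $x=\pi z$,*

$$\mathbf P\Big(g_{0,n}z\in S,\ \max_{0\le a\le b\le n}\chi(a,b)\ge\eta n\Big)\le e^{-Ln}.$$

The proof occupies the rest of the section. Suppose that the probability exceeds $e^{-Ln}$, and write $z_t=g_{0,t}z$.

### 4.1. The conditioned walk

By temperedness there is a function $\omega(t)\ge t$ with $\omega(t)/t\to\infty$ and $\sup_\mu\mathbf Ee^{\omega(\lceil\ell(g_1)\rceil)}<\infty$. Choose $A_0$ so that

$$\mathbf P\Big(\sum_{t\le n}\omega(\lceil\ell(g_t)\rceil)>A_0n\Big)\le\tfrac12e^{-Ln}.$$

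There are at most $2^{A_0n}$ sequences of $n$ positive integers with sum at most $A_0n$. We may therefore pass to a subevent $\mathcal A$ of probability at least $e^{-L_1n}$, where $L_1=L+A_0+1$, on which the numbers $\ell_t=\lceil\ell(g_t)\rceil$ are deterministic and $\sum_t\omega(\ell_t)\le A_0n$.

The growth of $\omega$ is used through the following property.

> (U) For all $A',\varepsilon>0$ there is $\alpha'>0$ such that, if $k$ positive integers satisfy $\sum\omega(\ell_t)\le A'k$, then any collection of at most $\alpha'k$ of them has sum less than $\varepsilon k$.

Let $\mathbf Q=\mathbf P(\cdot\,|\mathcal A)$, and let $\mathcal F_t$ be generated by $g_1,\dots,g_t$. Let $Z_t$ be the density of $\mathbf Q$ on $\mathcal F_t$, and put $\xi_t=\log(Z_t/Z_{t-1})$. Then

$$\mathbf E_{\mathbf Q}\xi_t\ge0,\qquad\sum_{t\le n}\mathbf E_{\mathbf Q}\xi_t\le L_1n,\qquad\mathbf E_{\mathbf Q}\xi_t^-\le\mathbf E_{\mathbf Q}e^{-\xi_t}\le1. \tag{13}$$

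Write $\nu_t$ for the $\mathbf Q$-law of $x_t$, and put $\mathbf Q_t=Z_t\mathbf P$. Under $\mathbf Q_t$, the walk follows $\mathbf Q$ until time $t$ and is unconditioned afterwards.

Call a time $i\in[\alpha n,(1-\alpha)n]$ *regular* if

$$\sum_{i<t\le i+k}(\omega(\ell_t)+\xi_t^+)\le\frac{Ak}2\quad(k\le n-i),\qquad\chi(i,i+k)\ge\frac{\eta k}2\quad(k\le\alpha n). \tag{14}$$

We claim that for suitable $\alpha$ and $A$, depending only on $L,\eta$ and $\mathfrak M$,

$$\sum_i\mathbf Q(i\text{ is regular})\ge\alpha n. \tag{15}$$

On a path in $\mathcal A$, choose $a\le b$ and a unit vector $v$ with $|Dg_{a,b}v|\ge e^{\eta n}$. Put $y_t=\log|Dg_{a,t}v|-\eta(t-a)/2$. The sequence $i\mapsto\min_{i\le t\le b}y_t$ rises by at least $\eta n/2$ on $[a,b]$. It can rise from $i$ to $i+1$ only if the minimum is attained at $i$, and then it rises by at most $\ell_{i+1}$.

By (U), there are at least $5\alpha n$ such times $i$, for a suitable $\alpha>0$. At least $2\alpha n$ of them lie in $[\alpha n,b-\alpha n]$, and these satisfy the second condition in (14). Now take $A=2(A_0+L_1+1)/\alpha$. By (13) and the one-sided maximal inequality, the expected number of times violating the first condition is at most $\alpha n$. This proves (15).

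Fix $i$. Call an event $G\in\mathcal F_e$ *negligible, of length $e-i$*, if $\mathbf Q_a(G)\le e^{-A(e-i)}$ for some $a\in[i,e]$. By (14), this implies

$$\mathbf Q(G,\ i\text{ is regular})\le e^{-A(e-i)/2}. \tag{16}$$

The remaining constants are chosen in this order.

1. Take $W,\theta,K_1$ from Section 3, for the present $A$ and $\eta$. Put $\epsilon_1=\theta/(12W)$ and $K_0=\max\{K_1,4A/c_1\}$.
2. Take an integer $m_0>400(L_1+2A_0+1)/(\alpha\theta)$, and then a large integer $\Omega$.
3. Given $K'$, take $K_2$ from Lemma 5 below, and then $r$ from Proposition 1.
4. Take $j_0$ large, then the neighborhood of $\mu_0$ small, and finally $n$ large.

Put $k_j=\Omega^j$, and let $J$ be the largest integer with $2k_J\le\alpha n$. The *levels* are $j_0\le j\le J$. The *block* $(j,a)$ is the time interval $(a,a+k_j]$. It splits into $\Omega$ consecutive *sub-blocks* of length $k_{j-1}$. To the time $i$ we attach, at level $j$, the block with $a=i+k_{j-1}$.

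If $i$ is regular and $\Omega$ is large, then (14) and (U) give, for each attached block,

$$\sum_{\text{block}}\ell_t\le Ak_j,\qquad\chi(a,a+k_j)\ge\frac{\eta k_j}4,\qquad\sum_{\text{any sub-block}}\ell_t\le\frac{\theta k_j}{1000W}. \tag{17}$$

### 4.2. Traps at many levels

With $\delta_j=e^{-Wk_j}$, set

$$H_{j,a}=\{x:\nu_a(B(x,3\delta_j))>\delta_j^{d-\epsilon_1}\}.$$

This set is covered by at most $\delta_j^{\epsilon_1-d}$ balls of radius $6\delta_j$. Level $j$ is called *heavy for $i$* if $x_a\in H_{j,a}$ at $a=i+k_{j-1}$. Proposition 1 cannot be applied at a heavy level. The next lemma shows that a heavy level itself supplies traps for the levels below it.

**Lemma 5.** *There is $K_2$, independent of $j_0$ and $n$, with the following property. For every $i\in[\alpha n,(1-\alpha)n]$ and every level $j$ there is a list of triples $(S',N',e)$, of length bounded independently of $j_0$ and $n$, such that, with $a=i+k_{j-1}$:*

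- *$N'$ and $e$ are deterministic, $a+k_j\le e\le n$, and $K_0(e-i)\le\log N'\le K_2k_j/2$;*
- *$S'$ is an $\mathcal F_a$-measurable $(N',c_1)$-trap.*

*If $i$ is regular, then outside negligible events there are $m_0$ levels which are not heavy and whose list contains a triple with $z_e\in S'$.*

*Proof.* Put the triple $(S,N,n)$ of Theorem 3 on the lists of the top $m_0$ levels. This settles the case in which no level is heavy.

For the finitely many levels $j\le j_0+2m_0+2$, (N1) gives $\mathbf P(g_1x\in B(y,6\delta_j))\le C\delta_j^d$ near $\mu_0$, for all $x,y$ and with $C$ independent of $j_0$. Hence

$$\mathbf Q_{a-1}(x_a\in H_{j,a})\le C\delta_j^{\epsilon_1}\le e^{-Ak_{j-1}}$$

for large $\Omega$. So heaviness of these levels is negligible.

Fix $j'>j_0+2m_0+2$. We construct traps which settle the case in which $j'$ is the least heavy level. Put

$$e=i+k_{j'-1},\qquad\delta=\delta_{j'},\qquad j^*=j'-m_0-2,\qquad a^*=i+k_{j^*}.$$

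Note that $\log(1/\delta)=W\Omega(e-i)$. For large $\Omega$, each fixed power of $\delta^{-1}$ below therefore dominates $e^{CA(e-i)}$ and $e^{K_0(e-i)}$.

Choose $l_0$ with $2^{-l_0}d\le\epsilon_1/4$. Put $\epsilon_2=\min\{\epsilon_1/(4l_0),c_02^{-l_0}\}$ and $h_l=\delta^{2^{-l}}$. Starting from $E_0=H_{j',e}$, define

$$E_{l+1}=\big\{y:\operatorname{vol}\big(E_l[h_l]\cap B(y,3h_{l+1})\big)\ge\delta^{\epsilon_2}h_{l+1}^d\big\}.$$

Integration over $y$ gives $\operatorname{vol}E_{l+1}[h_{l+1}]\le C\delta^{-\epsilon_2}\operatorname{vol}E_l[h_l]$. Thus $\operatorname{vol}E_{l_0}[h_{l_0}]\le C\delta^{3\epsilon_1/4}$, which forces $E_{l_0}=\emptyset$. It follows that $H_{j',e}$ is covered by the sets $G_l=E_l\setminus E_{l+1}$, $l<l_0$.

Fix $l$, write $N_l=1/h_l$, and put $\psi=(1-N_l\operatorname{dist}(\cdot,G_l))^+$. The set $G_l[h_l]$ has relative volume at most $C\delta^{\epsilon_2}$ in every ball of radius $h_{l+1}=h_l^{1/2}$. The Gaussian bound for the heat kernel of $M$ gives $e^{h_l\Delta}\psi\le C\delta^{\epsilon_2}$. The function $\phi=\psi-e^{h_l\Delta}\psi$ satisfies

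$$|\phi|\le1,\qquad\|\phi\|_{H^{-1}}\le Ch_l^{1/2},\qquad\operatorname{Lip}\phi\le CN_l.$$

Its pullback to $F$ is therefore admissible in Lemma 3 with $N=N_l$. Define

$$E^*=\{x:\nu_{a^*}(B(x,2N_l^{-2\beta}))>N_l^{-2\beta d+\beta/2}\}.$$

We use two traps, according to whether $x_{a^*}\in E^*$.

*First trap.* The set $E^*[CN_l^{-2\beta}]$ has volume at most $C'N_l^{-\beta/2}$. By (5),

$$\{gz_i:\ell(g)\le A(e-i),\ gx_i\in E^*\}$$

is an $(N_l^{2\beta},c_1)$-trap. It contains $z_{a^*}$ if $i$ is regular and $x_{a^*}\in E^*$. Put it, with end time $a^*$, on the lists of the levels $j^*-m_0,\dots,j^*-1$.

*Second trap.* For $I\in\mathcal I(N_l^{-\beta})$ put

$$\mathfrak m_I=\frac{\nu_{a^*}|_{I\setminus E^*}}{\max\{\nu_{a^*}(I),N_l^{-\beta d}\}}.$$

Balls of radius $N_l^{-2\beta}$ have $\mathfrak m_I$-mass at most $N_l^{-\beta/2}$. Lift $\mathfrak m_I$ to $F$ by a measurable section. Let $S'$ be the trap of Lemma 3 for $\phi$, the frame $z_{a^*}$, and the cell $I$ containing $x_{a^*}$. Put it, with end time $e$, on the lists of the levels $j^*+1,\dots,j^*+m_0$.

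Fix $g$ with $\ell(g)\le A(e-i)$. If some frame over $I$ is not mapped by $g$ into its trap, then

$$\mathfrak m_I(g^{-1}G_l)\le\int\psi\circ g\,d\mathfrak m_I\le N_l^{-c_0}+C\delta^{\epsilon_2}\le C'\delta^{\epsilon_2}.$$

The denominators in the definition of $\mathfrak m_I$ have bounded sum. Therefore

$$\mathbf Q_{a^*}\big(\ell(g_{a^*,e})\le A(e-i),\ x_{a^*}\notin E^*,\ x_e\in G_l,\ z_e\notin S'\big)\le C\delta^{\epsilon_2},$$

and this event is negligible.

If $j'$ is the least heavy level, then $x_e\in G_l$ for some $l$. Outside negligible events, one of the two traps catches the path, and it is listed at $m_0$ levels below $j'$. Each level $j$ receives traps only from levels $j'\le j+2m_0+2$, and possibly the trap $S$. This bounds the length of its list and the ratio $\log N'/k_j$. $\square$

### 4.3. Thin blocks

Fix an attached block $(j,a)$, write $k=k_j$, and use the lengths $w,\kappa,\delta$ of Section 3. Take a triple $(S',N',e)$ on its list and a time $b\in(a,a+k]$. With $S'$ held fixed, define

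$$S'_b=\big\{z':\mathbf P\big(g_{b,e}z'\in S',\ \ell(g_{b,e})\le A(e-i)\big)\ge N'^{-c_1/4}\big\}.$$

For $z'\in S'_b[N'^{-2}]$, the same inequality holds with $S'[1/N']$ in place of $S'$. Integrating over $z'$ gives

$$\operatorname{vol}S'_b[N'^{-2}]\le N'^{c_1/4}e^{A(e-i)}N'^{-c_1}\le N'^{-c_1/2}.$$

Thus $S'_b$ is an $\mathcal F_a$-measurable $(N'^2,c_1/4)$-trap. The $\mathbf Q$-law of $(z_a,S'_b)$, restricted to $\{x_a\notin H_{j,a}\}$, is a test measure to which Proposition 1 applies.

The following events are negligible:

- $z_e\in S'$, $\ell(g_{b,e})\le A(e-i)$ and $z_b\notin S'_b$, by the definition of $S'_b$;
- $x_a\notin H_{j,a}$, $z_b\in S'_b$, and $x_a$ lies in no cell rich for $g_{a,b}$, by (8);
- the conclusion of Proposition 1 fails for $g_{a,b}$;
- $\|g_t\|_{r+1}>e^{\theta k/100}$ for some $t$ in the block, by temperedness.

For fixed $i$, we have used at most $Ct$ negligible events of length $t$, with $C$ independent of $j_0$ and $n$. All lengths are at least $k_{j_0-1}$. For large $j_0$, (16) shows that $i$ is regular and one of these events occurs with $\mathbf Q$-probability at most $\alpha/2$.

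For a triple on the list and a time $b$, let $\mathcal X$ be the set of points $x\notin H_{j,a}$ with the following three properties: $x$ lies in a cell rich for $g_{a,b}$; the bound (9) holds at $x$ for $g_{a,b}$; and

$$\operatorname{diam}g_{a,t}B(x,20w)\le e^{-\theta k/3}\qquad(a\le t\le b).$$

The set $\mathcal X$ depends only on $g_{a+1},\dots,g_b$. Call the attached block *thin* if the last, deterministic condition in (17) holds and $x_a$ belongs to one of the sets $\mathcal X$. Blocks not attached to any $i$ are never thin. Call a block *defective* if

$$\sum_{\text{sub-blocks }(a',b']}\chi(a',b')-\chi(a,a+k)>\theta k/200.$$

A block which satisfies (17) and is not defective satisfies (12). Indeed, for $a\le t\le t'\le a+k$, subadditivity gives

$$\chi(a,t)+\chi(t,t')-\chi(a,t')\le\chi(a,t)+\chi(t,t')+\chi(t',a+k)-\chi(a,a+k).$$

Split the first three terms on the right at the ends of the sub-blocks. At most two sub-blocks are cut, so the right side is at most $\theta k/200+4\theta k/(1000W)\le\theta k/100$.

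Suppose now that $i$ is regular and no negligible event occurs. By Lemma 4 and Proposition 1, each of the $m_0$ blocks provided by Lemma 5 is thin or defective. With (15), this yields

$$\sum_{j=j_0}^J\ \sum_{\alpha n\le a<n}\mathbf Q\big((j,a)\text{ is thin or defective}\big)\ge m_0\alpha n/2. \tag{18}$$

### 4.4. The entropy inequality

We show that the left side of (18) has an upper bound independent of $m_0$. For $t>n$ put $g_t=\mathrm{id}$ and $\ell_t=\xi_t=0$.

Assign to the block $(j,a)$ the length $\varepsilon_{j,a}=\exp(-W\sum_{a<t\le a+k_j}\ell_t)$, and let $\mathbf g=(g_{a+1},\dots,g_{a+k_j})$. For $I\in\mathcal I(\varepsilon_{j,a})$, let $\Lambda_{j,a}(I,\mathbf g)$ be the density, relative to $\mathbf P$, of the $\mathbf Q$-law of $\mathbf g$ given $x_a\in I$. Set it equal to 1 on null cells. Writing $I(x)$ for the cell of $x$, define

$$R_j(a)=\mathbf E_{\mathbf Q}\log\Lambda_{j,a}(I(x_a),\mathbf g).$$

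This is a relative entropy. Monotonicity of relative entropy and the Gibbs inequality give

$$0\le R_j(a)\le\sum_{a<t\le a+k_j}\mathbf E_{\mathbf Q}\xi_t,\qquad R_j(a)\ge\mathbf E_{\mathbf Q}\log\Phi(I(x_a),\mathbf g), \tag{19}$$

the latter for every $\Phi\ge0$ with $\sum_I\nu_a(I)\mathbf E_{\mathbf P}\Phi(I,\mathbf g)\le1$.

**Proposition 2.** *Let $a_s=a+sk_{j-1}$ for $0\le s<\Omega$. There is $C_2$, depending only on $M$, such that for every level $j$,*

$$R_j(a)\ge\sum_sR_{j-1}(a_s)+\frac{\theta k_j}5\,\mathbf Q\big((j,a)\text{ is thin}\big)-\Omega\log(2C_2).$$

*Proof.* Write $k=k_j$, and let $\varepsilon_s,\Lambda_s,\mathbf g_s$ be the data of the $s$th sub-block. Let $C_2$ bound the number of cells of any $\mathcal I(\varepsilon)$ within distance $2\varepsilon$ of a point. For $u=1,2$ put

$$\Pi_u(x,\mathbf g)=\prod_sC_2^{-1}\max\big\{\Lambda_s(I,\mathbf g_s):\operatorname{dist}(g_{a,a_s}x,I)\le u\varepsilon_s\big\}.$$

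For fixed $x$, each factor has $\mathbf P$-expectation at most 1 conditionally on the preceding sub-blocks.

Choose a point $x_I$ in each $I\in\mathcal I(\varepsilon_{j,a})$. Under $\mathbf Q$, the map $g_t$ is $e^{\ell_t}$-Lipschitz. So $x_a\in I$ implies $\operatorname{dist}(g_{a,a_s}x_I,x_{a_s})\le\varepsilon_s$, and hence

$$\mathbf E_{\mathbf Q}\log\Pi_1(x_{I(x_a)},\mathbf g)\ge\sum_sR_{j-1}(a_s)-\Omega\log C_2. \tag{20}$$

If the block cannot be thin, (19) finishes the proof. Otherwise the last condition in (17) gives $\varepsilon_s\ge e^{-\theta k/3}$. We claim that each of the sets $\mathcal X$ satisfies

$$\mathbf E_{\mathbf P}\sum_{I\cap\mathcal X\ne\emptyset}\nu_a(I)\,\Pi_1(x_I,\mathbf g)\le Ce^{-\theta k/4}. \tag{21}$$

First integrate out the factors with $a_s\ge b$. Denote the remaining products by $\Pi'_u$. Let $(y_p)$ be a maximal $w$-separated subset of $\mathcal X$. By (9), the set $\mathcal X\cap B(y_p,w)$ contains a $\delta$-net with at most $Ce^{-\theta k/3}(w/\delta)^d$ points. None of these points lies in $H_{j,a}$, and the cells $I$ have diameter at most $\delta$. The cells meeting $\mathcal X\cap B(y_p,w)$ therefore have total $\nu_a$-mass at most

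$$Ce^{-\theta k/3}w^d\delta^{-\epsilon_1}=Ce^{-\theta k/4}w^d.$$

For such a cell and any $x\in B(y_p,w/2)$, the orbits of $x_I$ and $x$ stay $e^{-\theta k/3}$-close until time $b$. Thus $\Pi'_1(x_I,\mathbf g)\le\Pi'_2(x,\mathbf g)$. The balls $B(y_p,w/2)$ are disjoint, so

$$\sum_{I\cap\mathcal X\ne\emptyset}\nu_a(I)\,\Pi'_1(x_I,\mathbf g)\le Ce^{-\theta k/4}\int_M\Pi'_2(x,\mathbf g)\,dx.$$

Taking expectations proves (21).

There are at most $Ck$ sets $\mathcal X$. For large $j_0$, the function

$$\Phi(I,\mathbf g)=\tfrac12\Pi_1(x_I,\mathbf g)\big(1+e^{\theta k/5}\,1\{I\text{ meets some }\mathcal X\}\big)$$

is therefore admissible in (19). Together with (20), this proves the proposition. $\square$

*End of the proof of Theorem 3.* Put

$$R'_j(a)=\sum_{a<t\le a+k_j}\ell_t-\mathbf E_{\mathbf Q}\chi(a,a+k_j).$$

This lies between 0 and twice the sum of the $\ell_t$ over the block. By subadditivity of $\chi$,

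$$R'_j(a)\ge\sum_sR'_{j-1}(a_s)+\frac{\theta k_j}{200}\,\mathbf Q\big((j,a)\text{ is defective}\big).$$

Let $t_j=k_{j+1}+\dots+k_J\le\alpha n$, and set

$$B_j=k_j^{-1}\sum_{a\ge t_j}\big(R_j(a)+R'_j(a)\big).$$

Terms with $a\ge n$ vanish. Each $a'\ge t_{j-1}$ is the start of a sub-block of exactly $\Omega$ blocks $(j,a)$ with $a\ge t_j$. Hence

$$B_j\ge B_{j-1}+\frac\theta{200}\sum_{\alpha n\le a<n}\mathbf Q\big((j,a)\text{ is thin or defective}\big)-\frac{n\log(2C_2)}{k_{j-1}}.$$

We have $B_{j_0-1}\ge0$, while $B_J\le(L_1+2A_0)n$ by (13) and (19). For large $j_0$, the error terms sum to at most $n$. Summing over $j$ and using (18), we obtain

$$\frac{\theta m_0\alpha}{400}\le L_1+2A_0+1.$$

This contradicts the choice of $m_0$. $\square$

## 5. Control of the transition operator

Let $\Delta_j$, $j\ge0$, be the spectral projection of $(1-\Delta_F)^{1/2}$ onto $[e^j,e^{j+1})$. Fix $s>0$ and write $T=T_\mu$. By temperedness there is $B\ge1$ with $\|T^*\|_{H^t\to H^t}\le e^B$ for $|t|\le s+1$.

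**Proposition 3.** *There are $K\ge4(B+1)$, $c>0$ and $j_1$ such that, near $\mu_0$, for $j\ge j_1$ and $n=\lceil j/K\rceil$,*

$$\sum_{j'}e^{s|j'-j|}\,\|\Delta_{j'}T^{*n}\Delta_j\|_{L^2\to L^2}\le e^{-cn}. \tag{22}$$

*Proof.* The definition of $B$ gives $\|\Delta_{j'}T^{*n}\Delta_j\|\le Ce^{Bn-(s+1)|j-j'|}$. So the terms with $|j-j'|\ge(B+1)n$ have sum at most $Ce^{-n}$. For the other terms, $j,j'\in[Kn/2,2Kn]$.

Let $f$ and $\phi$ be unit vectors in the ranges of $\Delta_j$ and $\Delta_{j'}$. Put $g=g_{0,n}$ and $L=s(B+1)+1$. We will show that for every small $\eta>0$ there is $K$ such that

$$\Big|\mathbf E\int f\,\phi\circ g\,d\zeta\Big|\le Ce^{-Ln}+Ce^{-c_2n/4}\,1\{|j-j'|\le2C_3\eta n\}, \tag{23}$$

where $C_3$ depends only on $d$. Taking $2sC_3\eta\le c_2/8$ then gives (22).

Fix an integer $p$ with $(p-D)\eta\ge L$. Discard the paths on which $\|g_t\|_2>e^{\eta n}$ for some $t\le n$, or on which $\sum_{t\le n}\log(2\|g_t\|_{p+q+3})>A_1n$. For large $A_1$, temperedness and Cauchy–Schwarz bound their contribution by $Ce^{-Ln}$.

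Let $\vartheta:[0,\infty)\to[0,1]$ be smooth, equal to 1 on $[0,1]$ and to 0 on $[2,\infty)$. Using Hilbert–Schmidt norms, define

$$\vartheta_\pm(x)=\vartheta\Big(e^{-4\eta n}\sum_{a\le b\le n}|Dg_{a,b}(x_a)^{\pm1}|^2\Big).$$

Split the integral with the partition of unity

$$b_0=\vartheta_+\vartheta_-,\qquad b_+=1-\vartheta_+,\qquad b_-=\vartheta_+(1-\vartheta_-).$$

On the retained paths, every quantity built from the cutoffs, the maps $g^{\pm1}$, their Jacobians and the derivatives used below is at most $e^{C_4n}$. The constant $C_4$ does not depend on $K$.

*The term $b_0$.* On its support, the chain rule bounds $Dg$, $(Dg)^{-1}$ and $D^2g$ by $e^{8\eta n}$. So the derivative of $g$ on $F$ and its inverse are bounded there by $e^{C_3\eta n}$, with $C_3\ge1$. Lemma 2 gives $\mathbf P(b_0(x)\ne0)\le Ce^{(d\eta-c_2)n}$. By Cauchy–Schwarz, this term is at most $Ce^{-c_2n/4}$ for small $\eta$.

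If $j>j'+2C_3\eta n$, we use instead

$$\Big|\int fb_0\,\phi\circ g\Big|\le\|f\|_{H^{-p}}\|b_0\,\phi\circ g\|_{H^p}\le Ce^{-pj}\big(e^{pj'+(p+D)C_3\eta n}+e^{(p-1)j'+C_4n}\big).$$

For large $K$ this is at most $Ce^{-Ln}$. The case $j'>j+2C_3\eta n$ is the same after the change of variables $\zeta\mapsto g^{-1}\zeta$.

*The term $b_+$.* Put $N=e^{j'}$. By Sobolev embedding, $\phi$ is admissible in Lemma 3. Partition $F$ into cells $I$ of diameter at most $N^{-\beta}$, each containing a ball of radius $N^{-\beta}/4$. Choose points $\zeta_I\in I$ and frames $z_I\in P_q$ over $\pi\zeta_I$. Replacing $b_+$ by $b_+(\zeta_I)$ on $I$ costs at most $e^{C_4n}N^{-\beta}$.

Let $m_I=\|f1_I\|_{L^2}(\operatorname{vol}I)^{1/2}$, so that $\sum_Im_I\le1$. By Cauchy–Schwarz, the measure $m_I^{-1}f1_I\,d\zeta$ has total variation at most 1, and it has mass at most $CN^{-\beta d/2}$ over each ball of radius $N^{-2\beta}$. Let $S_I$ be the corresponding trap of Lemma 3.

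For large $K$ we have $\ell(g)\le c_0\log N$. The cells with $gz_I\notin S_I$ therefore contribute at most $N^{-c_0}$ in total. By Cauchy–Schwarz, the expected contribution of the other cells is at most

$$e^{C_4n}\Big(\sum_I\|f1_I\|_{L^2}^2\ \mathbf P\big(gz_I\in S_I,\ b_+(\zeta_I)\ne0\big)\Big)^{1/2}.$$

For large $n$, the condition $b_+\ne0$ implies $\max\chi(a,b)\ge\eta n$. Apply Theorem 3 with rate $2(L+C_4)$. Take $K$ larger than the resulting $K_0$, and put $K'=2(D+4)K$. The last display is then at most $e^{-Ln}$. For large $K$, so are the two preceding errors.

*The term $b_-$.* Change variables by $g^{-1}$. This exchanges $f$ and $\phi$, and produces an amplitude of $C^1$ norm at most $e^{C_4n}$. On its support, the inverse walk expands by $e^{\eta n}$ on some time interval. The preceding argument, applied to the inverse walk, completes the proof of (23). $\square$

*Proof of Theorem 2.* Restrict all operators to distributions of integral zero. By (N2) and Doeblin's theorem, $T_{\mu_0}^{*m}\to0$ in norm from $L^2$ to $H^{s+1}$. The ranges of $\Delta_j$, $j<j_1$, are finite-dimensional spaces of smooth functions. Hence there is $m$ such that, near $\mu_0$, the left side of (22) is at most $1/2$ for $j<j_1$ and $n=m$.

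Put $n_j=m$ for $j<j_1$ and $n_j=\lceil j/K\rceil$ otherwise. After decreasing $c\le1$, (22) holds for every $j$ with $n=n_j$. We prove by induction on $n$ that, for $|t|\le s$ and all $j$,

$$\|T^{*n}\Delta_j\|_{L^2\to H^{t-1}}\le C'e^{tj-cn}. \tag{24}$$

If $n<n_j$, the left side is at most $Ce^{Bn+(t-1)j}$. This gives (24), because either $n<m$ or $j\ge Kn$. If $n\ge n_j$, write

$$T^{*n}\Delta_j=\sum_{j'}\big(T^{*(n-n_j)}\Delta_{j'}\big)\big(\Delta_{j'}T^{*n_j}\Delta_j\big).$$

The induction hypothesis and (22) give (24) with the same $C'$. Summing over $j$ proves (2).

Now use (2) with a larger value of $s$. The series

$$\rho_\mu=1+\sum_{n\ge0}T^{*n}(T^*1-1)=\lim_nT^{*n}1$$

converges in $H^s$ uniformly near $\mu_0$, and its terms are continuous in $\mu$. Its sum is an invariant probability density. Every probability measure $\nu$ belongs to $H^{-D}$, so (2) gives $T^{*n}(\nu-\rho_\mu)\to0$. This proves uniqueness. $\square$

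## 6. An application to weak coupling and Lyapunov exponents

Let $\mu_\lambda$ be the law of a product of $\lceil\lambda^{-2}\rceil$ independent copies of (1). Let $\mu_0$ be the law at time one of the stochastic flow [Kun]

$$dx=\sum_iX_i(x)\circ dW_i+Y(x)\,dt,$$

whose generator is $\mathcal L=\frac12\sum_iX_i^2+Y$.

**Proposition 4.** *The laws of products of at most $\lceil\lambda^{-2}\rceil$ copies of (1), together with $\mu_0$, form a tempered set. Moreover, $\mu_\lambda\to\mu_0$ weakly. Under the coupling hypothesis, $\mu_0$ is nondegenerate.*

*Proof.* Let $\xi$ belong to the dual of the bundle of $r$-jets of functions, on whose fibers $\mathcal G$ acts linearly. Since $X_\sigma$ is centered, Taylor expansion and homogeneity give

$$\mathbf E|\mathcal T_{\lambda,\sigma}^{\pm1}\xi|^{2p}\le(1+C_{r,p}\lambda^2)|\xi|^{2p}.$$

By iteration, all derivatives of the products and of their inverses have uniformly bounded moments at each point. Integration over $M$ and Sobolev embedding give temperedness. By Arzelà–Ascoli, the laws are tight in $\mathcal G$.

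On each $M^m$, the operators $\lambda^{-2}(T_\lambda-1)$ converge on smooth functions to the generator of the $m$-point motion of the flow. Smooth functions form a core, so the $m$-point laws converge [Kal, Theorem 19.28]. This identifies the limit as $\mu_0$.

By Appendix C, (C2) implies that $\mathfrak v$ realizes all jets of all orders. Equivalently, its lifts span every tangent space of every $P_r$. This is the parabolic Hörmander condition, under which a diffusion has a jointly smooth transition density [Hör, IK]. The inverse of the time-one map has the law of the time-one map for the fields $-X_i,-Y$, which have the same algebra $\mathfrak v$. This proves (N1).

By (C1), the noise fields alone satisfy the bracket condition on the connected manifold $F$. The transition density there is smooth, and it is strictly positive by the strong maximum principle [Bon]. This proves (N2). $\square$

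*Proof of Theorem 1.* Take $s$ large in terms of $k$. Theorem 2 and Proposition 4 give, for small $\lambda$, $|t|\le s$ and $\int h=0$,

$$\|T_\lambda^{*n}h\|_{H^{t-1}}\le Ce^{-c\lambda^2n}\|h\|_{H^{t+1}}. \tag{25}$$

As in the proof of Theorem 2, there is a unique invariant probability measure. Its density is $\rho_\lambda=\rho_{\mu_\lambda}$. It tends uniformly to $\rho_{\mu_0}>0$, so it is positive for small $\lambda$. Part (iii) follows from (25) by duality.

Put $A_\lambda=\lambda^{-2}(1-T_\lambda^*)$ and $A_0=-\mathcal L^*$. The first derivative of $T^*_\lambda$ at $\lambda=0$ vanishes. By Taylor's formula with integral remainder, $\lambda\mapsto A_\lambda$ is $C^l$ up to $\lambda=0$ as a map into the bounded operators $H^{t+l+3}\to H^t$.

On distributions of integral zero, $A_\lambda$ has the two-sided inverse

$$G_\lambda=\lambda^2\sum_{n\ge0}T_\lambda^{*n},\qquad G_0=\int_0^\infty e^{u\mathcal L^*}du.$$

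By (25), and by (2) for $\mu_0$, these inverses are uniformly bounded from $H^{t+1}$ to $H^{t-1}$. We now use, as in [GL], the identity

$$G_\lambda-G_{\lambda'}=G_\lambda(A_{\lambda'}-A_\lambda)G_{\lambda'}. \tag{26}$$

It shows first that $G_\lambda$ is Lipschitz in $\lambda$, with a fixed loss of derivatives. It then shows that $G_\lambda$ is differentiable with derivative $-G_\lambda A'_\lambda G_\lambda$. By induction, $G_\lambda$ is $C^k$ with a loss depending only on $k$. Since

$$\rho_\lambda=1-G_\lambda A_\lambda1,$$

Sobolev embedding proves (i).

Let $J_p(g,\zeta)$ be the factor by which $Dg$ expands volume on the $p$-dimensional subspace of the flag $\zeta$. The invariant measure is ergodic, because it is unique. It is also absolutely continuous, so a flag drawn from it is almost surely in general position with respect to the Oseledets filtration of the future. The ergodic theorem gives

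$$\sum_{l=1}^p\gamma_l(\lambda)=\int_F\rho_\lambda(\zeta)\ \mathbf E\log J_p(\mathcal T_{\lambda,\sigma},\zeta)\,d\zeta. \tag{27}$$

The expectation is smooth in $(\lambda,\zeta)$. It is $\mathcal O(\lambda^2)$, because its first-order term is linear in $X_\sigma$. Dividing (27) by $\lambda^2$ and using (i) proves (ii). $\square$

*Proof of Corollary 1.* Let $\mathcal N_\lambda$ be the open set of tuples which, together with their inverses, are at distance less than $\lambda^3$ from $(\mathcal T_{\lambda,\sigma}^{\pm1})_\sigma$ in $C^{\lceil1/\lambda\rceil}$. Take any sequence $\lambda_n\to0$ and any tuples in $\mathcal N_{\lambda_n}$. The proof of Proposition 4 shows that the laws of their $\lceil\lambda_n^{-2}\rceil$-fold products form a tempered sequence converging to $\mu_0$.

Consequently there are $\lambda_0,c,C$ such that (25) holds, and the invariant density is positive, for all tuples in $\mathcal N_\lambda$ with $\lambda\le\lambda_0$. Otherwise, counterexamples for $(\lambda_0,c,C)=(1/n,1/n,n)$ would contradict Theorem 2. Along a smooth family in $\mathcal N_\lambda$, the identities (26) and (27) apply with the parameter of the family in place of $\lambda$. $\square$

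## Appendix A: Sublevel sets of polynomials

**Lemma 6.** *Let $p$ be a real polynomial on $\mathbb R^d$ of degree at most $n$, with largest coefficient of modulus 1. There is $C=C(n,d)$ such that, for small $\delta$, the set $\{y\in B(0,1):|p(y)|<C^{-1}\delta^n\}$ is covered by $C\delta^{1-d}$ balls of radius $\delta$.*

*Proof.* Choose finitely many unit vectors $v$ such that the operators $\partial_v^l$ span the homogeneous differential operators of each order $l\le n$. On a line parallel to $v$, one has $|\partial_v^lp|\le(n/t)^l|p|$ at distance at least $t$ from the complex zeros of the restriction of $p$. By Fubini's theorem, outside a subset of $B(0,2)$ of volume $Ct$,

$$|\partial^\alpha p(y)|\le Ct^{-|\alpha|}|p(y)|\qquad\text{for all }\alpha.$$

Some derivative of $p$ at $y$, possibly of order zero, has modulus at least $C^{-1}$. Hence $|p(y)|\ge C^{-1}t^n$. If $t$ is a large constant multiple of $\delta$, Taylor's formula also gives $|p|\ge|p(y)|/2$ on $B(y,\delta)$. So the $\delta$-neighborhood of the sublevel set has volume at most $C\delta$, which proves the lemma. $\square$

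## Appendix B: Derivatives along an orbit

*Proof of Lemma 4.* Put $u=\theta k/100$, $\psi_b=\chi(0,b)$ and $\Psi=\eta k/4+u$. For $b\le\tau$ we have $\psi_b\le\Psi$ and $|\psi_b-\psi_{b-1}|\le u$. Work in normal coordinates along the orbit of $x$.

We first claim that, for $x'\in B(x,20w)$ and $a\le b\le\tau$,

$$\|Dg_{a,b}(x'_a)\|\le2e^{\psi_b-\psi_a+u}. \tag{28}$$

At $x'=x$ this holds without the factor 2, by (12). Suppose that (28) is known for all times before $b$. Then $|x'_t-x_t|\le40we^{\Psi+u}=40e^{-48u}$ for $t<b$. Hence $E_t=Dg_t(x'_{t-1})-Dg_t(x_{t-1})$ has norm at most $Ce^{-47u}$ for $t\le b$. In the identity

$$Dg_{a,b}(x'_a)-Dg_{a,b}(x_a)=\sum_{a<t\le b}Dg_{t,b}(x_t)\,E_t\,Dg_{a,t-1}(x'_a),$$

the right side has norm at most $Cke^{\psi_b-\psi_a-44u}$. This proves (28) by induction, together with the bound on the diameters.

Next we show, by induction on $l\le r+1$, that on $B(x,20w)$

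$$|D^lg_{0,b}|\le e^{\psi_b+(l-1)\Psi+(6l-4)u}\qquad(b\le\tau).$$

The case $l=1$ follows from (28). For $l\ge2$, the chain rule writes $D^lg_{0,b}$ as a sum of at most $C_rk$ terms

$$Dg_{t,b}\;D^pg_t\big(D^{l_1}g_{0,t-1},\dots,D^{l_p}g_{0,t-1}\big),\qquad p\ge2,\quad l_1+\dots+l_p=l.$$

Each term is at most

$$Ce^{\psi_b-\psi_t+p\psi_{t-1}+(l-p)\Psi+(6l-4p+2)u}\le Ce^{\psi_b+(l-1)\Psi+(6l-5)u}.$$

This closes the induction for large $k$. In particular, $|D^lg_{0,\tau}|\le e^{l(\eta k/4+7u)}$. Since $e^{-\theta k/3}/w=e^{\eta k/4+\theta k/6}$, (7) follows. $\square$

## Appendix C: Lie algebras of vector fields

**Lemma 7.** *A Lie algebra of vector fields which realizes all 3-jets at a point realizes all jets of every order there.*

*Proof.* It suffices to show that every monomial field $x^\alpha\partial_i$ is the leading term of an element of the algebra. For $|\alpha|\le3$ this is the hypothesis. For $|\alpha|\ge4$ use induction and the formula

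$$[x_ix_j\partial_i,\ x^{\alpha-e_j}\partial_i]=(\alpha_i-1-2\delta_{ij})\,x^\alpha\partial_i,\qquad\alpha_j\ge1.$$

If $\alpha_i\notin\{0,3\}$, take $j=i$. Otherwise some $j\ne i$ has $\alpha_j\ge1$, and we take that $j$. In both cases the coefficient is nonzero. $\square$

**Lemma 8.** *For an open and dense set of pairs $(X_1,X_2)$ of smooth vector fields, the Lie algebra they generate realizes all 3-jets at every point.*

*Proof.* Openness follows from compactness. Let $n_3$ be the dimension of the space of 3-jets. At a point where $X_1\ne0$, choose coordinates with $X_1=\partial_1$. The 3-jets of

$$(\operatorname{ad}X_1)^{4l}X_2=\partial_1^{4l}X_2,\qquad0\le l\le n_3+d,$$

consist of disjoint sets of Taylor coefficients of $X_2$. Their failure to span is therefore an algebraic condition of codimension $d+2$. The same holds where $X_2\ne0$, and the vanishing of both fields has codimension $2d$. All these codimensions exceed $d$, so Thom's jet transversality theorem gives density. $\square$

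Finally, consider the example (3). Condition (C1) is clear, and $\mathfrak v$ contains $\partial$ and $b^{(l)}\partial$ for all $l\ge1$. Suppose that a nonzero functional $\sum_{l\le3}c_l\partial^l|_{x_0}$ annihilates these fields. Then $c_0=0$, and analyticity gives $c_1b''+c_2b'''+c_3b''''=0$. Every nonzero frequency $n$ of $b$ then solves $c_1+ic_2n-c_3n^2=0$. Since $b$ is real, it has at most one pair $\pm n$ of nonzero frequencies. This is the case excluded in Remark 2.
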